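\documentclass[10pt,oneside]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hv}{\hat v}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\bA}{\bar A}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Saturation of the Weibel instability]{Saturation of the Weibel Instability and Nonlinear Stability of Equilibria of the Vlasov-Maxwell System}
\author{Claude}
\date{Autonomous unpublished manuscript}

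\begin{abstract}
We determine the size reached by the Weibel instability in the $1\frac12$-dimensional relativistic Vlasov-Maxwell system, for equilibria that decrease with the particle energy. Near threshold, let $\gamma$ be the growth rate and $k$ the wave number. The magnetic field of every small perturbation stays below $C\gamma^2/k$ for all time. If the perturbation has negative free energy, the field also exceeds $c\gamma^2/k$ at arbitrarily late times. This proves the magnetic trapping law of plasma physics. For a plasma with small anisotropy $\Delta$, the instability generates a field energy density of at most $C\Delta^5$, uniformly in time and in the period, and this order is attained. We also prove a nonlinear stability criterion for inhomogeneous electromagnetic equilibria, both in $1\frac12$ dimensions and in three dimensions with axial symmetry. No relation between ions and electrons is assumed.
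\end{abstract}

\maketitle

\section{Introduction}

\subsection{The relativistic Vlasov-Maxwell system}
A collisionless plasma of ions ($\sigma=1$) and electrons ($\sigma=-1$) obeys the relativistic Vlasov-Maxwell (RVM) system
\begin{subequations}\label{rvm}
\begin{gather}
\partial_tf^\sigma+\hv\cdot\nabla_xf^\sigma+\sigma\left(E+E^{ext}+\hv\times(B+B^{ext})\right)\cdot\nabla_vf^\sigma=0,\\
\partial_tE=\nabla\times B-j,\qquad \nabla\cdot E=\rho,\qquad \partial_tB=-\nabla\times E,\qquad\nabla\cdot B=0.
\end{gather}
\end{subequations}
Here $\jp v=\sqrt{1+|v|^2}$, $\hv=v/\jp v$, $\rho=\int\sigma f\,dv$ and $j=\int\sigma\hv f\,dv$. We usually omit the superscript $\sigma$, and \emph{every integral in $v$ includes the sum over the species}.

For symmetric equilibria that decrease with the particle energy, Lin and Strauss \cite{LS1,LS3} found a selfadjoint operator $\cL^0$ whose sign decides whether there is a growing mode. Ben-Artzi \cite{BA1,BA2} and Ben-Artzi and Holding \cite{BH} gave conditions for a growing mode without monotonicity. Our starting point is \cite{BA2}, where the two species are unrelated. Spectral criteria leave two questions open. How large does a growing mode become? Is an equilibrium without growing modes stable for the nonlinear system?

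Our main results concern the first question. The nonlinear instability theorems of \cite{GS,LS2,HN} show that some solutions leave a neighborhood of the equilibrium. They do not identify the size that the field reaches, and they say nothing about later times. For the instability of an anisotropic plasma discovered by Weibel \cite{We}, Davidson, Hammer, Haber and Wagner \cite{DHHW} proposed that growth stops when the bounce frequency of magnetically trapped particles equals the growth rate. In our units this reads
\begin{equation}\label{law}
|B|\sim\gamma^2/k .
\end{equation}
An ordinary bifurcation would give a much larger amplitude. The corresponding ``trapping scaling'' for electrostatic waves was long disputed (see \cite{BMT}). It is supported by simulations and by the formal unstable manifold expansions of Crawford \cite{Cr}; see also \cite{BMY}. At small anisotropy $\Delta$, \eqref{law} predicts a magnetic energy density of order $\Delta^5$, as does the quasilinear theory of \cite{PA}. Competing estimates are compared with simulations in \cite{Ru}. On the rigorous side, \cite{BGHP} treats the linear stability of steady states at the trapping scale in a model equation. We know of no earlier proof of trapping scaling, from above and from below, for the time evolution of a Vlasov equation. Theorems \ref{thm1} and \ref{thm2} prove \eqref{law} and the $\Delta^5$ law.

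On the second question, Guo \cite{Guo} gave sufficient conditions for nonlinear stability that do not contain the nonlocal stabilizing terms of $\cL^0$. Lin and Strauss \cite{LS2} reached the sharp criterion for purely magnetic equilibria in $1\frac12$ dimensions. Theorem \ref{thm3} allows electric fields, unrelated species and axisymmetric equilibria in $\R^3$.

Several ingredients come from earlier work. Gardner \cite{Ga} and Shepherd \cite{Sh} used conserved functionals to bound instabilities. Convex duality and additional Casimirs are used in \cite{Lin,LS2}, and the closely related rearrangement method in \cite{LMR}. A free energy term of order $5/2$ appears in the formal theory of Ogawa and Yamaguchi \cite{OY}. Our lower bound uses a Chetaev function, in the spirit of \cite{GSS}.

We add two ideas. First, a Casimir that records the maximum of the equilibrium at each value of the canonical momentum yields an exact inequality with a positive term of order $5/2$. Second, this inequality controls the nonlinear terms in the Chetaev argument up to the amplitude \eqref{law}, without any derivative of $f$. The argument can therefore be restarted at any time, however filamented $f$ has become.

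\subsection{The $1\frac12$ Dimensional Case}
Here $x\in\R/P\mathbb Z$, $v\in\R^2$, the fields are $(E_1,E_2,0)$ and $(0,0,B)$, and the external fields are replaced by a constant background charge $n_0$:
\begin{gather*}
\partial_tf+\hv_1\partial_xf+\sigma(E_1+\hv_2B)\partial_{v_1}f+\sigma(E_2-\hv_1B)\partial_{v_2}f=0,\\
\partial_tE_1=-j_1,\qquad\partial_xE_1=n_0+\rho,\qquad\partial_tE_2+\partial_xB=-j_2,\qquad\partial_tB+\partial_xE_2=0.
\end{gather*}
As in \cite{BA2}, $B$ has mean zero. Thus $B=\partial_x\psi$ and $E_2=-\partial_t\psi$ with $\psi$ periodic, and the canonical momentum $v_2+\sigma\psi$ is constant along particle paths. We regard $\psi$ as part of the state. \emph{Integrals in $x$ are averages over a period.} We write $\iint$ for the phase space integral and $\|\cdot\|$ for the $L^2$ norm in $x$.

An equilibrium has fields $E^0=(-\partial_x\phi^0,0)$, $B^0=\partial_x\psi^0$ and densities
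$$f^{0,\sigma}=\mu^\sigma(e,p),\qquad e=\jp v+\sigma\phi^0,\qquad p=v_2+\sigma\psi^0 .$$
We assume that $\mu^\sigma\in C^1(\R^2)$ and that, for some $\Lambda\ge1$ and $\alpha>4$,
\begin{equation}\tag{M}\label{M}
\mu_e\le0,\qquad\mu(+\infty,p)=0,\qquad|\mu_e|+|\mu_p|\le\Lambda(1+|e|)^{-\alpha}.
\end{equation}
The Weibel instability concerns homogeneous equilibria. For these we assume in addition that
\begin{equation}\tag{W}\label{W}
\begin{gathered}
\phi^0=\psi^0=0,\qquad\mu\in C^2,\qquad|\mu_{ee}|\le\Lambda(1+|e|)^{-\alpha},\\
\mu^\sigma_e\le-1/\Lambda\ \text{ on }\{|v-(0,p_*)|\le1/\Lambda\}\ \text{ for some $\sigma$ and some }|p_*|\le\Lambda .
\end{gathered}
\end{equation}
A homogeneous equilibrium carries no current: $\int\sigma\hv_2\mu\,dv=0$.

A \emph{solution} is a $C^1$ solution for $t\ge0$ with $0\le f\le C_T\jp v^{1-\alpha}$ on each interval $[0,T]$. Smooth data with compact support in $v$ have such a solution by the theory of Glassey and Schaeffer \cite{GSc}; see \cite{GS,LS2} for the periodic problem.

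\subsection{The Axisymmetric Case}\label{axi}
This case occurs only in Theorem \ref{thm3}. We consider \eqref{rvm} in $\R^3$, for one or two species. Let $r$ be the distance to the axis, $\tau$ the azimuthal unit vector, and $v_\tau=v\cdot\tau$. The external fields are smooth, static and axisymmetric:
$$E^{ext}=-\nabla\phi^{ext},\qquad B^{ext}=\nabla\times(\psi^{ext}\tau)+B^{ext}_\tau\tau .$$
We assume that $\sigma\phi^{ext}$ is bounded below for each species present. An equilibrium has finite energy fields $E^0=-\nabla\phi^0$, $B^0=\nabla\times(\psi^0\tau)$, with potentials vanishing at infinity, and
$$f^0=\mu(e,p),\qquad e=\jp v+\sigma(\phi^0+\phi^{ext}),\qquad p=r\left(v_\tau+\sigma(\psi^0+\psi^{ext})\right).$$
We assume that $\mu\in C^1(\R^2)$, that $-\Lambda\le\mu_e\le0$, and that the plasma is confined. By this we mean that there are numbers $e_0<e_1$ and closed sets $I^\sigma\subset\R$ such that
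\begin{equation}\tag{C}\label{C}
\mu^\sigma=0\text{ unless }e\le e_0\text{ and }p\in I^\sigma,\qquad S=\{(\sigma,x,v):e\le e_1,\ p\in I^\sigma\}\text{ is bounded}.
\end{equation}
A solution is an axisymmetric $C^1$ solution on some interval $[0,T)$, with $f\geq0$ compactly supported on compact time intervals and $E,B$ continuous in $L^2$. Then $B=\nabla\times(\psi\tau)+B_\tau\tau$, and $r(v_\tau+\sigma(\psi+\psi^{ext}))$ is constant along particle paths. Here $\psi$ belongs to the space $\cH$ of axisymmetric $L^6$ functions with finite norm $\|\psi\|_\cH=\|\nabla\times(\psi\tau)\|=\|\nabla(\psi\tau)\|$.

To treat both cases together, in $1\frac12$ dimensions we set $\tau=(0,1)$, $\phi^{ext}=0$, $\nabla\times(\psi\tau)=\partial_x\psi$ and $\cH=H^1(\R/P\mathbb Z)$.

\subsection{Main Results}
The distance of a state from the equilibrium is
$$d=\iint(\jp v+|\phi^{ext}|)\,|f-f^0|+\|E-E^0\|+\|B-B^0\|+\|\psi-\psi^0\|_\cH ,$$
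and the same formula defines the distance between two states. We put
$$\omega^2=\int\mu\,\jp v^{-1}(1-\hv_\tau^2)\,dv .$$

Assume first \eqref{M} and \eqref{W}. The dispersion function is
\begin{equation}\label{D}
D(\lambda,k)=\max_{\beta\in\R}\left\{\lambda^2+k^2(1-\beta^2)+\omega^2-\int|\mu_e|(\beta-\hv_2)^2\frac{k^2\hv_1^2}{\lambda^2+k^2\hv_1^2}\,dv\right\}.
\end{equation}
The function $L(k)=D(0,k)$ is the symbol of $\cL^0$, and it increases with $k>0$. The \emph{anisotropy} is
$$\Delta=-L(0+)=\int\hv_2\mu_p\,dv-\Big(\int\mu_p\,dv\Big)^2\Big/\int|\mu_e|\,dv .$$
If $\Delta>0$, then $L$ has one positive zero $k_c=2\pi/P_c$. For $0<k\le k_c$, the unique root $\gamma\ge0$ of $D(\gamma,k)=0$ is the growth rate at wave number $k$. These facts are checked in \S\ref{operators}.

In \S\ref{reform} we define two conserved quantities, $\F$ and $\G\ge\F$, and we call $\G$ the \emph{free energy}. Both vanish at the equilibrium and are continuous for $d$ on states with a common bound on $f$. If $f$ is a rearrangement of $f^0$ at each value of the canonical momentum, both equal the energy minus that of the equilibrium.

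\begin{thm}[The trapping law]\label{thm1}
There are constants $\varepsilon_0,c,C>0$, depending only on $\Lambda$ and $\alpha$, with the following property. Assume \eqref{M}, \eqref{W}, $\Delta>0$ and $P_c\le P\le(1+\varepsilon_0)P_c$. Let $k=2\pi/P$ and $z=\gamma/k$. Consider a solution with
$$\|\psi(0)\|+k^{-1}\|B(0)\|\le\varepsilon_0k^4,\qquad\G\le\varepsilon_0k^{10}.$$
\begin{enumerate}[(i)]
\item For all $t\ge0$,
$$\|f-f^0\|_{L^1}+\|\psi\|_{L^\infty}+k^{-1}(\|E\|+\|B\|)\le C\big(z^2+\G_+^{2/5}\big).$$
\item If $\G<0$, every time interval of length $C\gamma^{-1}\log(2+z^5/|\G|)$ contains a time at which $\|B\|\ge c\gamma^2/k$. In particular
\begin{equation}\label{twosided}
c\,\frac{\gamma^2}k\le\limsup_{t\to\infty}\|B(t)\|\le\sup_{t\ge0}\|B(t)\|\le C\,\frac{\gamma^2}k .
\end{equation}
If $P>P_c$, there are smooth data with $\G<0$, compactly supported in $v$, arbitrarily close to the equilibrium.
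\item Let $P>P_c$, and let $\xi_+$ be the coefficient of the growing mode, defined in \eqref{xi}. If
$$0\le\G\le\varepsilon_0z^5\qquad\text{and}\qquad|\xi_+(0)|>C\left(z^{-2}\|\psi(0)\|^2+z^{-3}\G\right),$$
then $c\gamma^2/k\le\sup_{t\ge0}\|B(t)\|\le C\gamma^2/k$.
\end{enumerate}
\end{thm}

Since $\G<0$ is an open condition, \eqref{twosided} holds on an open set of data whose closure contains the equilibrium. Part (iii) covers the usual way of seeding the instability. If only $E_2$ is perturbed, by $\epsilon$ times a function with nonzero first Fourier coefficient, then $|\xi_+(0)|$ is proportional to $\epsilon$ and $\G$ to $\epsilon^2$. Part (i) also gives stability at the threshold $P=P_c$.

The next theorem allows any number of growing modes and data of any size.

\begin{thm}[The $\Delta^5$ law]\label{thm2}
There are constants $\varepsilon_1,c,C>0$, depending only on $\Lambda$ and $\alpha$, with the following property. Assume \eqref{M}, \eqref{W} with $p_*=0$, and $|\mu_p|\le\varepsilon_1(1+|e|)^{-\alpha}$. Then for every period $P$, every solution and every $t\ge0$,
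\begin{equation}\label{delta5}
\|E(t)\|^2+\|B(t)\|^2+\int\min(|\psi(t)|,1)^{5/2}dx\le C\left(\Delta_+^5+\F_+\right).
\end{equation}
If $\Delta>0$ and $P\ge C\Delta^{-1/2}$, there are solutions with $\F<0$, starting arbitrarily close to the equilibrium, such that $\limsup_{t\to\infty}\|B(t)\|^2\ge c\Delta^5$.
\end{thm}

An example is $\mu^\pm=\exp(-e/T)\big(1+\epsilon p^2/(1+p^2)\big)$ for $e\ge0$, where $\Delta$ is a positive multiple of $\epsilon$.

We turn to inhomogeneous equilibria. Let $\Pi$ be the orthogonal projection of $L^2(|\mu_e|\,dx\,dv)$ onto the functions of $(\sigma,e,p)$. For $a\in\cH$ define
\begin{equation}\label{form}
\cL(a)=\max_{\phi\in\dot H^1}\left\{\|\nabla\times(a\tau)\|^2+\int\omega^2a^2dx-\|\nabla\phi\|^2-\iint|\mu_e|\,\big|(1-\Pi)(\phi-\hv_\tau a)\big|^2\right\}.
\end{equation}

\begin{defi}[Nonlinear stability]
The equilibrium is \emph{nonlinearly stable} if for all $K,\epsilon>0$ there is $\eta>0$ such that every solution with $f(0)\le K$ and $d(0)<\eta$ satisfies $d(t)<\epsilon$ as long as it exists. In $1\frac12$ dimensions, $d(t)$ is minimized over translations in $x$.
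\end{defi}

\begin{thm}\label{thm3}
A $1\frac12$-dimensional equilibrium satisfying \eqref{M} is nonlinearly stable if $\cL\ge0$ and $\cL$ vanishes only on multiples of $\partial_x\psi^0$. An axisymmetric equilibrium as in \S\ref{axi} is nonlinearly stable under axisymmetric perturbations if $\cL(a)>0$ for all $a\neq0$.
\end{thm}

In $1\frac12$ dimensions, $\cL$ is the quadratic form of $\cL^0$ when each particle sees a single potential well (Lemma \ref{compare}). For such equilibria, with $\mu_e<0$, a negative direction of $\cL$ produces a growing mode \cite{LS3}. The criterion is then sharp apart from the case of a larger kernel. With several wells, and in three dimensions, it may be more restrictive than $\cL^0\ge0$, and we do not decide the cases in between. All three theorems use $\mu_e\le0$ and concern perturbations that keep the symmetry. The perturbed densities need not be monotone.

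In \S\ref{convex} we construct the Casimir, and in \S\ref{reform} we derive the identity on which all the proofs rest. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in \S\ref{threshold}, \S\ref{large} and \S\ref{inhom} respectively. The facts about the linearized problem are collected in \S\ref{operators}.

\section{Convex Analysis Setup}\label{convex}
The equilibrium determines $\mu$ only on the range of $(e,p)$. We change $\mu$ outside this range and call the result $\tmu(s,p)$. Let $m=m(p)=\sqrt{1+p^2}$. In the homogeneous case $m$ is the least energy of a particle with momentum $p$.

For Theorems \ref{thm1} and \ref{thm2} we set $s_*=0$, $b=m$ and
\begin{equation}\label{flat}
\tmu(s,p)=\mu(\max(s,m),p)\qquad(s\ge s_*).
\end{equation}
For Theorem \ref{thm3} we set $s_*=\inf e-1$, $b=1$ and $\tmu=\mu$ for $s\ge s_*$. In both cases we put $\tmu(s,p)=\tmu(s_*,p)+(s_*-s)/b$ for $s<s_*$. Then $\tmu$ is nonincreasing and uniformly Lipschitz in $s$. Suppressing $p$, we define for $g\ge0$
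\begin{align*}
M(s)&=\int_s^\infty\tmu(y)\,dy,&\Phi(g)&=\sup_{s\in\R}\,(-sg-M(s)),\\
h(g,s)&=\Phi(g)+sg+M(s),&R(s,w)&=\int_0^w(\tmu(s)-\tmu(s+y))\,dy .
\end{align*}

\begin{lemma}\label{fenchel}
The function $h$ is nonnegative, continuous in $g$, and zero at $g=\tmu(s)$. Moreover
\begin{gather}
h(g,s)\le M(s)+(s-s_*)g+\tfrac12bg^2\qquad(s\ge s_*),\label{hbound}\\
h(g,s+w)=h(g,s)+w\,(g-\tmu(s))+R(s,w).\label{shift}
\end{gather}
If $\ell$ is a Lipschitz constant of $\tmu$ on $[s-|w|,s+|w|]$, then
\begin{equation}\label{young}
|w\,(g-\tmu(s))|\le h(g,s)+\tfrac12\ell w^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $h(g,s)=\sup_{s'}\int_{s'}^s(g-\tmu(y))\,dy$. This gives the sign, the zero and \eqref{hbound}. A finite supremum of affine functions is continuous on $[0,\infty)$. The identity \eqref{shift} follows from the definitions. Applying it to $\pm w$, and using $h\ge0$ and $R\le\frac12\ell w^2$, gives \eqref{young}.
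\end{proof}

The flat part of \eqref{flat} produces the term responsible for saturation. We write $y_-=\max(-y,0)$.

\begin{lemma}\label{taylor}
Assume \eqref{M} and \eqref{W}, and use \eqref{flat}. For $e\geq m$ and $|w|\le\frac12$,
\begin{align}
\tmu(e+w)-\mu(e)&=\mu_e\big(w+(w+e-m)_-\big)+O(e^{-\alpha}w^2),\label{t1}\\
R(e,w)&=\tfrac12|\mu_e|\big(w^2-(w+e-m)_-^2\big)+O(e^{-\alpha}|w|^3).\label{t2}
\end{align}
On all of $\R$, the function $\tmu(\cdot,p)$ has Lipschitz constant at most $\Lambda/m$.
\end{lemma}

\begin{proof}
We have $\tmu(e+w)=\mu(e+w')$ with $w'=w+(w+e-m)_-$ and $|w'|\le|w|$. Taylor's formula gives \eqref{t1}, and integration in $w$ gives \eqref{t2}. The slope of $\tmu$ has modulus at most $\Lambda m^{-\alpha}$ for $s>0$, and modulus $1/m$ for $s<0$.
\end{proof}

\section{Reformulation of the Problem}\label{reform}

\subsection{The Conserved Quantities}
Given a state, put
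$$a=\psi-\psi^0,\qquad g(x,v)=f(x,v-\sigma a\tau),\qquad\kappa=\jp{v-\sigma a\tau}-\jp v .$$
Then $|\kappa|\le|a|$ and $\kappa=-\sigma\hv_\tau a+O(a^2)$. The shift preserves volume and turns the canonical momentum of the state into the equilibrium function $p(x,v)$. Hence every convergent integral $\iint\Gamma(\sigma,g,p)$ is conserved. So is the energy
$$H=\iint(\jp v+\sigma\phi^{ext})f+\tfrac12\|E\|^2+\tfrac12\|B\|^2 .$$
Let $H^0$ be the energy of the equilibrium, and define
$$\F=H-H^0+\iint\big(\Phi(g)-\Phi(\mu)\big).$$
The integral converges by \eqref{hbound}, since $M(e)$ and $e\mu$ are integrable. Under \eqref{W} we also define
$$\chi=\frac pm,\qquad\I=\iint\sigma\chi\,(g-\mu),\qquad\nu=\int\mu\,e^{-3}dv,\qquad\G=\F+\I^2/\nu .$$

\begin{lemma}\label{cont}
On states with $f\le K$, the functional $\F$ is continuous at the equilibrium, and $\|g-\mu\|_{L^1}\to0$ as $d\to0$. Under \eqref{W}, both $\F$ and $\G$ are continuous at every such state.
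\end{lemma}

\begin{proof}
In $1\frac12$ dimensions, convergence of states gives uniform convergence of $a$. Hence $g$ converges in $L^1(\jp v\,dx\,dv)$.

In three dimensions let $d\to0$. Then $\|g-\mu\|_{L^1}\le\|f-f^0\|_{L^1}+C\|a\|_\cH\to0$. The density $\int f\,dv$ is bounded in $L^1\cap L^{4/3}$ and $a\to0$ in $L^6$, so $\iint|a|f\to0$. Thus the integral of $g$ against $\jp v+|\phi^{ext}|$ converges to that of $\mu$, and $g\to\mu$ in the weighted $L^1$ norm.

In both cases $\iint\Phi(g)$ converges, by \eqref{hbound} and the generalized dominated convergence theorem.
\end{proof}

\subsection{The Basic Identity}

\begin{lemma}\label{identity}
For every state and every $\phi\in\dot H^1$,
\begin{equation}\label{id}
\begin{split}
\F={}&\iint\big(h(g,e)+(\kappa+\sigma\phi)(g-\mu)\big)+\iint(\kappa+\sigma\hv_\tau a)\mu\\
&+\tfrac12\|B-B^0\|^2-\tfrac12\|\nabla\phi\|^2+\tfrac12\|E-E^0+\nabla\phi\|^2 .
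\end{split}
\end{equation}
Moreover $\iint(\kappa+\sigma\hv_\tau a)\mu=\frac12\int\omega^2a^2dx+O(\iint\mu|a|^3)$.
\end{lemma}

\begin{proof}
The kinetic energy is $\iint(\jp v+\kappa)g$. Gauss' law and the equilibrium Amp\`ere law give
$$\int E^0\cdot(E-E^0)\,dx=\iint\sigma\phi^0(g-\mu),\qquad\int B^0\cdot(B-B^0)\,dx=\iint\sigma\hv_\tau a\mu .$$
Also $h(g,e)=\Phi(g)-\Phi(\mu)+e(g-\mu)$. This proves \eqref{id} for $\phi=0$. The terms containing $\phi$ cancel, because $\int(E-E^0)\cdot\nabla\phi\,dx=-\iint\sigma\phi(g-\mu)$. The last claim is Taylor's formula for $\jp v$, whose third derivatives are bounded.
\end{proof}

\section{Analysis Near the Threshold}\label{threshold}
In this section the equilibrium and the period are as in Theorem \ref{thm1}. All constants depend only on $\Lambda$ and $\alpha$. Let $\beta(k)$ be the maximizer in \eqref{D} for $\lambda=0$, and put
$$\delta=-L(k)\ge0,\qquad\theta_0=\sigma(\beta(k)-\hv_2).$$
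By Lemmas \ref{symbol} and \ref{rate}, if $\varepsilon_0$ is small then
\begin{equation}\label{sizes}
k\le C,\qquad\delta\le3\varepsilon_0k^2,\qquad cz\le\delta\le Cz,\qquad L(nk)\ge cn^2k^2\quad(|n|\ge2).
\end{equation}

\subsection{The Trapping Inequality}
Write $a=\psi=\sum a_n\ee^{inkx}$, and set
$$A=|a_1|,\qquad a_\perp=a-2\operatorname{Re}(a_1\ee^{ikx}),\qquad|a|_*^2=\sum(1+n^2)|a_n|^2=\|a\|^2+k^{-2}\|B\|^2 .$$
Then $\|a\|_{L^\infty}\le2|a|_*$. We choose
$$\phi=\sum_{n\ne0}\beta(nk)a_n\ee^{inkx},\qquad w=\kappa+\sigma\phi+\sigma\chi a_0,\qquad\cR=\iint h(g,e+w)\geq0 .$$
Since $|\beta|\le1$, we have $|\phi|_*\le|a|_*$ and $|w|\le C|a|_*$.

\begin{prop}\label{key}
There is $r_0>0$ such that every state with $|a|_*\le r_0k^4$ satisfies
\begin{equation}\label{star}
\cR+\tfrac12\|E+\nabla\phi\|^2+ck^2|a_\perp|_*^2+c|a|_*^{5/2}\le\G+\delta A^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{shift}, the first integral in \eqref{id} equals $\cR-\iint R(e,w)-a_0\I$. We insert \eqref{t2} and $w=\sigma(\phi-\hv_2a+\chi a_0)+O(|a|_*^2)$. By Parseval's identity,
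\begin{align*}
\F={}&\cR+\tfrac12\|E+\nabla\phi\|^2+\tfrac12\sum_{n\ne0}L(nk)|a_n|^2+\mathcal T\\
&+\tfrac12a_0^2\Big(\omega^2-\int|\mu_e|(\chi-\hv_2)^2dv\Big)-a_0\I+O(|a|_*^3),
\end{align*}
where $\mathcal T=\frac12\iint|\mu_e|(w+e-m)_-^2$. By Lemma \ref{hardy}, the two terms containing $a_0$ add up to at least $\frac14\nu a_0^2-\I^2/\nu$, and $\nu\geq c$. With \eqref{sizes} we obtain
$$\cR+\tfrac12\|E+\nabla\phi\|^2+ck^2|a_\perp|_*^2+\mathcal T\le\G+\delta A^2+C|a|_*^3 .$$
It suffices to prove
\begin{equation}\label{gain}
k^2|a_\perp|_*^2+\mathcal T\ge c|a|_*^{5/2},
\end{equation}
since the cubic term is then absorbed for small $r_0$.

By \eqref{W} and the strict monotonicity of $\chi$, there are a species and a rectangle $\{|v_1|\le c,\ p\in J\}$, with $|J|\ge c$, on which $|\mu_e|\ge c$ and $|\theta_0|\ge c_1>0$. On this rectangle $\theta_0$ has a fixed sign. Hence $2\theta_0\operatorname{Re}(a_1\ee^{ikx})\le-c_1A$ there, for $x$ in a third of the period. Moreover
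$$w=2\theta_0\operatorname{Re}(a_1\ee^{ikx})+O(|a_\perp|_*+|a|_*^2),\qquad0\le e-m\le\tfrac12v_1^2 .$$
Suppose that $|a_\perp|_*\le c_2A$, where $c_2$ and $r_0$ are small. Then $w+e-m\le-c_1A/2$ for these $x$, for $p\in J$ and for $|v_1|\le c\sqrt A$. Thus $\mathcal T\ge cA^{5/2}\ge c|a|_*^{5/2}$. If instead $|a_\perp|_*>c_2A$, then $k^2|a_\perp|_*^2\ge ck^2|a|_*^2\ge c|a|_*^{5/2}$, because $|a|_*\le k^4$. This proves \eqref{gain}.
\end{proof}

We split the perturbation as
$$g-\mu=g_1+g_2,\qquad g_1=\tmu(e+w)-\mu(e),\qquad g_2=g-\tmu(e+w).$$
The function $g_1$ is even in $v_1$, and $|g_1|\le C|a|_*e^{-\alpha}$. For $g_2$, \eqref{young} and Lemma \ref{taylor} give two bounds, valid for real $\eta=\eta(\sigma,x,v)$:
\begin{align}
\iint|\eta g_2|&\le\cR+\tfrac12\iint\big(|\mu_e|+C\varrho\,e^{-\alpha}\big)\eta^2&&\text{if }|w|+|\eta|\le\varrho\le\tfrac12,\label{F1}\\
\iint|\eta g_2|&\le\cR+C\iint\eta^2/m&&\text{for every }\eta.\label{F2}
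\end{align}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
Let $y=z^2+\G_+^{2/5}$, so that $y\le C\varepsilon_0^{2/5}k^4$. As long as $|a|_*\le r_0k^4$, \eqref{star} gives $c|a|_*^{5/2}\le\G_++\delta|a|_*^2$, and therefore $|a|_*\le Cy$. For small $\varepsilon_0$ this is less than $r_0k^4/2$. By continuity, \eqref{star} and $|a|_*\le Cy$ hold for all time.

The right side of \eqref{star} is then at most $Cy^{5/2}\le Ck^2y^2$. Hence $\|E\|\le Cky$. Taking $\eta$ constant in \eqref{F1} gives $\|g_2\|_{L^1}\le Cy$. Finally, $\|f-f^0\|_{L^1}\le\|g-\mu\|_{L^1}+C\|a\|_{L^\infty}$ by \eqref{M}.
\end{proof}

\subsection{The Growing and Decaying Components}
Let $P>P_c$, and consider a solution as in Theorem \ref{thm1}. Let $\beta_\gamma$ be the maximizer in \eqref{D} for $\lambda=\gamma$, and put
$$\theta=\sigma(\beta_\gamma-\hv_2),\qquad q=\frac{z^2}{z^2+\hv_1^2},\qquad T_\pm=\frac\theta{\pm z+i\hv_1}.$$
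We write $[u]=\int\ee^{-ikx}u\,dx$ for the first Fourier coefficient, so that $[a]=a_1$. Define
\begin{equation}\label{xi}
\xi_\pm=\int T_\pm[g-\mu]\,dv-k(\dot a_1\pm\gamma a_1),\qquad\bA^2=A^2+\G_+/\delta .
\end{equation}

\begin{prop}\label{saddle}
There is $c_0>0$ such that, at every time when $\bA\le c_0z^2$,
\begin{gather}
|\xi_+|+|\xi_-|\le C\bA,\qquad\bA^2\le C\left(|\xi_+|^2+|\xi_-|^2+\G_+/\delta\right),\label{cone}\\
|\dot\xi_\pm\mp\gamma\xi_\pm|\le C\gamma z^{-2}\bA^2 .\label{ode}
\end{gather}
\end{prop}

\begin{proof}
If $\bA=0$, the state is the equilibrium by \eqref{star} and \eqref{F1}, so let $\bA>0$. From \eqref{sizes}, \eqref{star} and \eqref{F1},
\begin{equation}\label{apriori}
\cR\le\delta\bA^2,\qquad|a|_*+\|w\|_{L^\infty}+\|g-\mu\|_{L^1}\le C\bA,\qquad\|E\|+\|B\|\le Ck\bA .
\end{equation}
It matters that the constant in the first inequality is exactly $1$.

\emph{Step 1: proof of \eqref{cone}.} Let $X=(\xi_+-\xi_-)/2$ and $Y=(\xi_++\xi_-)/2$. Since $g_1$ is even in $v_1$,
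$$zX=\int\theta q\,[g_1+g_2]\,dv-\gamma^2a_1,\qquad Y=-i\int\frac{\theta\hv_1}{z^2+\hv_1^2}[g_2]\,dv-k\dot a_1 .$$
We have $[w]=\theta_0a_1+O(\bA^2)$. The function $(w+e-m)_-$ is at most $C\bA$ and is supported in $|v_1|\le C\sqrt{m\bA}$. So \eqref{t1} and \eqref{moments} give
$$\int\theta q\,[g_1]\,dv=-\delta(1+O(z))a_1+O(\bA^{3/2}).$$
Next let $Z=\int\theta q\,[g_2]\,dv$. For a suitable phase $\vartheta$ we have $|Z|=\iint\theta q\cos(kx+\vartheta)g_2$. Apply \eqref{F1} with $\eta=3\bA\theta q\cos(kx+\vartheta)$. By \eqref{moments},
$$3\bA|Z|\le\delta\bA^2+\tfrac12\cdot9\bA^2\cdot\tfrac12\cdot\tfrac\delta2(1+O(z)),\qquad\text{so}\qquad|Z|\le\big(\tfrac{17}{24}+O(z)\big)\delta\bA .$$
Now $\gamma^2=O(z)\delta$ and $\bA^{3/2}\le C\sqrt{c_0}\,\delta\bA$. For small $c_0$ and $\varepsilon_0$ it follows that
$$|zX+\delta a_1|\le\tfrac34\delta\bA .$$
Hence $|X|\le C\bA$ and $z|X|\ge\delta\big(\frac14\bA-\sqrt{\G_+/\delta}\big)$.

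For $Y$, use \eqref{F1} with $\eta=z\bA\theta\hv_1/(z^2+\hv_1^2)$. Since $\eta^2\le4\bA^2q$, the right side of \eqref{F1} is $O(z\bA^2)$. Also $\dot a_1=-[E_2]$. Thus $|Y|\le C\bA$, and \eqref{cone} follows.

\emph{Step 2: the equation for $\xi_\pm$.} Let $u=(u_1,u_2)$ be the velocity corresponding to the momentum $v-\sigma a\tau$. Put $F=\sigma(E_1+u_2B)$ and $\tilde g=g-\mu$. The field $(u_1,F)$ is divergence free in $(x,v_1)$, and the system gives
\begin{gather*}
\partial_t\tilde g+\partial_x(u_1\tilde g)+\partial_{v_1}(F\tilde g)=-F\mu_e\hv_1,\qquad\partial_xE_1=\int\sigma\tilde g\,dv,\\
(\partial_t^2-\partial_x^2+\omega^2)a=\int\sigma\hv_2\tilde g\,dv+N_0,\qquad N_0=\int\sigma(u_2-\hv_2)\tilde g\,dv+O(a^2).
\end{gather*}
Testing the first equation against $T_\pm\ee^{-ikx}$ yields
$$\frac d{dt}\int T_\pm[\tilde g]\,dv=-ik\int\hv_1T_\pm[\tilde g]\,dv-\int\sigma\mu_e\hv_1T_\pm\big([E_1]+ik\hv_2a_1\big)dv+N_1+N_2,$$
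where
$$N_1=-\int T_\pm\Big(ik[(u_1-\hv_1)\tilde g]+\sigma\mu_e\hv_1[(u_2-\hv_2)B]\Big)dv,\qquad N_2=\int\partial_{v_1}T_\pm\,[F\tilde g]\,dv .$$
We have $-ik\hv_1T_\pm=\pm\gamma T_\pm-k\theta$. The two field equations give
$$-k\int\theta[\tilde g]\,dv=-ik^2\beta_\gamma[E_1]+k\big(\ddot a_1+(k^2+\omega^2)a_1\big)-k[N_0].$$
The part of $i\hv_1T_\pm$ that is even in $v_1$ is $\theta(1-q)$. So by \eqref{mode},
$$-\int\sigma\mu_e\hv_1T_\pm\big([E_1]+ik\hv_2a_1\big)dv=ik^2\beta_\gamma[E_1]-k(\gamma^2+k^2+\omega^2)a_1 .$$
Combining these identities, we find
$$\dot\xi_\pm\mp\gamma\xi_\pm=N_1+N_2-k[N_0].$$

\emph{Step 3: the nonlinear terms.} We have $|u_1-\hv_1|\le|a||\hv_1|$, $|u_2-\hv_2|\le|a|$ and $|\hv_1T_\pm|\le2$. By \eqref{apriori}, $|N_1|+k|[N_0]|\le Ck\bA^2$. For $N_2$ we use
$$|F|\le|E_1|+|B|,\qquad|\partial_{v_1}T_\pm|\le\frac C{e\,(z^2+\hv_1^2)} .$$
The contribution of $g_1$ is at most $Ck\bA^2z^{-2}\int e^{-\alpha}q\,dv\le Ck\bA^2/z$. For $g_2$, the substitution $v_1=my$ gives
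$$\int\frac{|\partial_{v_1}T_\pm|^2}m\,dv\le C\int\frac{dp}{m^2}\int\Big(z^2+\frac{y^2}{1+y^2}\Big)^{-2}\frac{dy}{1+y^2}\le Cz^{-3}.$$
Apply \eqref{F2} with $\eta=k^{-1}z^2(|E_1|+|B|)|\partial_{v_1}T_\pm|$. Its right side is $O(z\bA^2)$, so the contribution of $g_2$ is also at most $Ck\bA^2/z$. Since $k/z=\gamma z^{-2}$, this proves \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
If $\G<0$, then \eqref{star} gives $\delta>0$ and $A^2\ge|\G|/\delta$ at all times. Also $\bA=A$. Let $V=|\xi_+|^2-|\xi_-|^2$, and consider a time interval on which $A\le c_0z^2$. On it $|V|\le CA^2\le Cz^4$. After decreasing $c_0$, Proposition \ref{saddle} gives
$$\dot V\ge2\gamma(|\xi_+|^2+|\xi_-|^2)-C\gamma z^{-2}A^3\ge c\gamma A^2\ge c\gamma\big(|V|+|\G|/z\big).$$
By integration, the interval has length less than $C\gamma^{-1}\log(2+z^5/|\G|)$. At a time when $A>c_0z^2$ we have $\|B\|\ge kA\ge c_0\gamma^2/k$. With (i), this proves \eqref{twosided}.

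It remains to find data with $\G<0$ when $\delta>0$. Let $0\le\zeta(\sigma,v)\le1$ be smooth and compactly supported in $\{\mu_e<0,\ v_1\ne0\}$. Take
$$\psi=\epsilon\cos kx,\qquad E_2=0,\qquad g=\mu+\epsilon\zeta\mu_e\theta_0\cos kx,$$
and let $E_1$ be the solution of Gauss' law with mean zero. For small $\epsilon$ we have $g\ge0$, since $\mu>0$ wherever $\mu_e<0$. Moreover $\I=0$ and $h(g,e)=\frac12|\mu_e|(\epsilon\zeta\theta_0\cos kx)^2+o(\epsilon^2)$, uniformly on the support of $\zeta$. By \eqref{shift}, and because $k^2\beta(k)=\int\sigma\mu_e\theta_0\,dv$,
$$\cR=\tfrac14\epsilon^2\int|\mu_e|(1-\zeta)^2\theta_0^2\,dv+o(\epsilon^2),\qquad\partial_x(E_1+\partial_x\phi)=\epsilon\cos kx\int\sigma|\mu_e|(1-\zeta)\theta_0\,dv .$$
Choose $\zeta$ so that $\int|\mu_e|(1-\zeta)\,dv$ is small enough. The expansion of $\F$ in the proof of Proposition \ref{key} then gives $\G\le-\delta\epsilon^2/8$ for small $\epsilon$. Finally, cut $f$ off at large $v$, mollify, restore the mass of each species by a constant factor, and recompute $E_1$. By Lemma \ref{cont} we can keep $\G<0$.
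\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
The upper bound follows from (i). Suppose that $A\le c_0z^2/2$ for all $t\ge0$. For small $\varepsilon_0$, this implies $\bA\le c_0z^2$. Let
$$W=|\xi_+|-Kz^{-2}\big(|\xi_-|^2+\G/\delta\big).$$
If $Kc_0\le1$, Proposition \ref{saddle} gives, for almost every $t$,
$$\dot W\ge\gamma|\xi_+|-C_1\gamma z^{-2}\big(|\xi_+|^2+|\xi_-|^2+\G/\delta\big),$$
where $C_1$ does not depend on $K$. Take $K=2C_1$, and decrease $c_0$ so that $Kc_0\le1$ and $C_1z^{-2}|\xi_+|\le\frac12$. Then $\dot W\ge\gamma W/2$. The hypothesis and \eqref{cone} give $W(0)>0$, so $W$ is unbounded. This contradicts $W\le C\bA$. Hence $\|B\|\ge c_0\gamma^2/(2k)$ at some time.
\end{proof}

\section{Analysis for Large Periods}\label{large}
When $P$ is large, the field energy no longer controls $\|\psi\|_{L^\infty}$ uniformly. We therefore need an inequality that holds pointwise in $x$, for all values of $\psi$. Assume the hypotheses of Theorem \ref{thm2}. Let
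$$\beta=\beta(0)=\int\mu_p\,dv\Big/\int|\mu_e|\,dv=O(\varepsilon_1),\qquad\varphi(a)=\beta\max(-1,\min(a,1)).$$
For a real number $a$, put $w=\kappa+\sigma\varphi(a)$ and
$$U(a)=\int\big((\kappa+\sigma\hv_2a)\mu-R(e,w)\big)dv=\int\big(M(e)-M(e+w)-\sigma\varphi(a)\mu\big)dv .$$
The two expressions agree because the equilibrium carries no current.

\begin{lemma}\label{potential}
If $\varepsilon_1$ is small, then $U(a)\ge c\min(|a|,1)^{5/2}-C\Delta_+^5$ for all $a\in\R$.
\end{lemma}

\begin{proof}
\emph{Small $a$.} We have $w=\sigma(\beta-\hv_2)a+O(a^2)$. By \eqref{t2},
$$U(a)=-\tfrac12\Delta a^2+\tfrac12\int|\mu_e|(w+e-m)_-^2\,dv+O(|a|^3).$$
Since $p_*=0$ and $\beta$ is small, the disc in \eqref{W} contains two rectangles $\{|v_1|\le c,\ p\in J_\pm\}$, with $|J_\pm|\geq c$, on which $\pm(\beta-\hv_2)\ge c$. Whatever the sign of $a$, on one of them $w+e-m\le-c|a|$ for $|v_1|\le c\sqrt{|a|}$. The integral is therefore at least $c|a|^{5/2}$. So there is $a_*\in(0,1/\Lambda)$, independent of $\varepsilon_1$, such that
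$$U(a)\ge-\tfrac12\Delta a^2+c|a|^{5/2}\ge\tfrac c2|a|^{5/2}-C\Delta_+^5\qquad(|a|\le a_*).$$

\emph{Large $a$.} We compare $\mu$ with the isotropic profile $\mu^\circ(e)=\mu(e,0)$. For $s\ge1$ let
$$M^\circ(s,p)=\int_s^\infty\mu^\circ(\max(y,m))\,dy=\int_s^\infty\mu^\circ(y)\,dy-\int_s^\infty\big(\mu^\circ(y)-\mu^\circ(m)\big)_+dy,$$
and set $U^\circ(a)=\int(M^\circ(e,p)-M^\circ(e+\kappa,p))\,dv$. For $s\ge m$ we have $|\mu(s,p)-\mu^\circ(s)|\le\varepsilon_1s^{1-\alpha}$. Also $|\varphi|\le C\varepsilon_1$, and $\max(e+\kappa,m)\ge\max(|v_1|,m)\ge e/\sqrt2$. Hence
$$|U(a)-U^\circ(a)|\le C\varepsilon_1\int e^{2-\alpha}dv\le C\varepsilon_1\qquad\text{for all }a\in\R .$$
In $U^\circ$, the terms $\int_s^\infty\mu^\circ$ cancel after a translation in $v_2$. What remains is
$$U^\circ(a)=\int\int_{\jp v}^\infty\Big(\mu^\circ(y)-\mu^\circ\big(m(v_2+\sigma a)\big)\Big)_+dy\,dv .$$
Let $|a|\ge a_*$ and $m_*=m(a_*/2)$. Take the species in \eqref{W}, $|v|\le a_*/4$ and $\jp v\le y\le m_*$. There the integrand is at least $(m_*-y)/\Lambda$. Thus $U^\circ(a)\ge c$, and $U(a)\ge c/2$ for small $\varepsilon_1$.
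\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\phi=\varphi(\psi)$ in \eqref{id}, so that $|\partial_x\phi|\le|\beta||B|$. By \eqref{shift} and $h\ge0$,
$$\F\ge\tfrac12(1-\beta^2)\|B\|^2+\tfrac12\|E+\nabla\phi\|^2+\int U(\psi)\,dx .$$
Lemma \ref{potential} now gives \eqref{delta5}.

Let $\Delta>0$. By Lemma \ref{symbol}, $k_c^2$ is comparable to $\Delta$. If $P\ge C\Delta^{-1/2}$, there is an integer $n$ with $(1+\varepsilon_0/2)P_c\le P/n\le(1+\varepsilon_0)P_c$. For the period $P/n$, the quantities $k^2$, $\delta$ and $z$ are all comparable to $\Delta$. Hence $\gamma^2/k=kz^2\ge c\Delta^{5/2}$. The solutions of Theorem \ref{thm1}(ii) with period $P/n$ are also $P$-periodic, with the same averages. They satisfy $\F\le\G<0$ and the required lower bound.
\end{proof}

\section{Inhomogeneous Equilibria}\label{inhom}
We now assume the hypotheses of Theorem \ref{thm3}. Constants may depend on the equilibrium and on the bound $K$ for $f$. In $1\frac12$ dimensions, let $\cH_0$ be the orthogonal complement of $\partial_x\psi^0$ in $\cH$. In three dimensions, let $\cH_0=\cH$. Put $\cS=\iint h(g,e)$.

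\begin{prop}\label{coercive}
There are $r_1>0$ and finitely many conserved quantities $\I_i$, with $|\I_i|\le C\|g-\mu\|_{L^1}$, such that every state with $f\le K$, $a\in\cH_0$ and $\|a\|_\cH\le r_1$ satisfies
$$\cS+\|a\|_\cH^2+\|E-E^0\|^2+\|B-B^0\|^2\le C\Big(\F_++\sum\I_i^2\Big).$$
\end{prop}

\begin{proof}
Write $\rho_a=\|a\|_\cH$, and let $\|\cdot\|_\mu$ be the norm of $L^2(|\mu_e|\,dx\,dv)$.

\emph{Step 1: the quadratic form.} The maximizer $\phi_a$ in \eqref{form} exists by the Lax-Milgram theorem. We give it mean zero in the periodic case. It is linear in $a$, and $\|\nabla\phi_a\|\le C\|a\|_\mu$. By Rellich's theorem, the map $a\mapsto w_a=\sigma(\phi_a-\hv_\tau a)$ is compact for $\|\cdot\|_\mu$, and $\cL(a)-\rho_a^2$ is weakly sequentially continuous. Since $\cL>0$ on $\cH_0\setminus\{0\}$, there is $c_3>0$ with $\cL(a)\ge2c_3\rho_a^2$ on $\cH_0$.

\emph{Step 2: more Casimirs.} For each species, $(e,p)\mapsto(\mu,p)$ is an injective local diffeomorphism on $\{\mu_e<0\}$. Hence the functions $\Gamma(\sigma,\mu,p)$, with $\Gamma(\sigma,\cdot)\in C_c^\infty(\R^2)$, are dense in the range of $\Pi$. Fix $\epsilon\in(0,\frac12)$. By compactness there are finitely many such $\Gamma_i$, and bounded linear functionals $l_i$ on $\cH$, such that
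$$\pi_a=\sum l_i(a)\Gamma_i(\sigma,\mu,p)\qquad\text{satisfies}\qquad\|\Pi w_a-\pi_a\|_\mu\le\epsilon\rho_a .$$
Define $\I_i=\iint\int_\mu^g\Gamma_i(\sigma,y,p)\,dy$. These quantities are conserved. By \eqref{young}, $(g-\mu)^2\le Ch(g,e)$. Taylor's formula then gives
$$\Big|\iint\pi_a(g-\mu)\Big|\le C_\epsilon\rho_a\Big(\cS+\sum|\I_i|\Big).$$

\emph{Step 3: duality.} Let $w=\kappa+\sigma\phi_a-\pi_a$. Below, $o(1)$ refers to $\rho_a\to0$ with $\epsilon$ fixed. We have $\|w-(1-\Pi)w_a\|_\mu\le\epsilon\rho_a+C\rho_a^2$. Put $y=|a|+|\phi_a|$ and $\Omega=\{x:y\le\rho_a^{1/4}\}$. For small $\rho_a$, we have $|w|\le2\rho_a^{1/4}$ on $\Omega$ and $|w|\le2y$ off $\Omega$. By \eqref{shift},
$$(1-\epsilon)h(g,e)+w(g-\mu)\ge-(1-\epsilon)R\Big(e,\frac w{1-\epsilon}\Big).$$
We claim that the integral of the right side over $x\in\Omega$ and all $v$ is at least
$$-\frac{\|w\|_\mu^2}{2(1-\epsilon)}-o(1)\rho_a^2\ \ge\ -\tfrac12\|(1-\Pi)w_a\|_\mu^2-(C_2\epsilon+o(1))\rho_a^2,$$
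where $C_2$ does not depend on $\epsilon$. In $1\frac12$ dimensions, $\Omega$ is the whole circle and $|w|\le C_\epsilon\rho_a$. The claim then follows from \eqref{M} and dominated convergence. In three dimensions the term $R$ vanishes off $S$ by \eqref{C}. The claim then follows from $\iint_Sw^2\le C_\epsilon\rho_a^2$ and the uniform continuity of $\mu_e$ on compact sets.

It remains to treat $x\notin\Omega$ in three dimensions. Off $S$ we have $h(g,e)\ge c\jp vg$. Indeed, in the supremum formula for $h$ take $s'=e_0$ if $e>e_1$, and $s'=s_*$ if $p\notin I^\sigma$. (If $e_0<s_*$, take $s'=s_*$ in both cases.) Let $n(x)$ be the density of the part of $g$ outside $S$. Since $g\le K$, the usual interpolation gives $\|n\|_{L^{4/3}}\le C\cS^{3/4}$. Since $\|y\|_{L^6}\le C\rho_a$,
$$\iint_{x\notin\Omega}|w||g-\mu|\le C\int_{\Omega^c}y(1+n)\,dx\le C\rho_a^{19/4}+C\rho_a^{11/8}\cS^{3/4}=o(1)(\rho_a^2+\cS).$$

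\emph{Step 4: conclusion.} Insert these bounds in \eqref{id} with $\phi=\phi_a$. With $B_\tau=0$ in $1\frac12$ dimensions, we get
$$\F\ge(\epsilon-o(1))\cS+(c_3-C_2\epsilon-o(1))\rho_a^2-C_\epsilon\rho_a\sum|\I_i|+\tfrac12\|E-E^0+\nabla\phi_a\|^2+\tfrac12\|B_\tau\|^2 .$$
Choose $\epsilon<c_3/(2C_2)$, and then $r_1$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
In $1\frac12$ dimensions, translate the state at each time so as to minimize $\|\psi-\psi^0\|_\cH$. Then $a\in\cH_0$, and $\F$ and the $\I_i$ are unchanged. In both cases $\|a(t)\|_\cH$ is continuous in $t$.

By Lemma \ref{cont}, $\F$ and the $\I_i$ tend to zero with $d(0)$. Proposition \ref{coercive} and a continuity argument show that $\cS$, $\|a\|_\cH$ and the field perturbations tend to zero uniformly in time. For small constant $\eta>0$, \eqref{young} gives $\|g-\mu\|_{L^1}\le\cS/\eta+C\eta$. Hence $\|f-f^0\|_{L^1}\to0$ uniformly in time.

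Finally, choose $C$ so that $\varpi=\jp v+\sigma\phi^{ext}+C$ is comparable to $\jp v+|\phi^{ext}|$. We have
$$\iint\varpi|f-f^0|=\iint\varpi(f-f^0)+2\iint\varpi(f^0-f)_+ .$$
The first term tends to zero by conservation of energy and mass. The second tends to zero by dominated convergence.
\end{proof}

\section{The Operators}\label{operators}
The first three lemmas assume \eqref{M} and \eqref{W}. Their constants depend only on $\Lambda$ and $\alpha$.

\begin{lemma}[Properties of $L$]\label{symbol}
For $k\ge k'\ge0$ we have $c(k^2-k'^2)\le L(k)-L(k')\le k^2-k'^2$, where $L(0)=-\Delta$. In particular, if $\Delta>0$ then $\Delta\le k_c^2\le C\Delta\le C$.
\end{lemma}

\begin{proof}
Let $\mathsf m_j=\int|\mu_e|\hv_2^j\,dv$. Then
$$\beta(k)=\frac{\mathsf m_1}{k^2+\mathsf m_0},\qquad L(k)=k^2+\omega^2-\mathsf m_2+\frac{\mathsf m_1^2}{k^2+\mathsf m_0}.$$
Integration by parts in $v_2$ gives $\mathsf m_1=\int\mu_p\,dv$ and $\mathsf m_2-\omega^2=\int\hv_2\mu_p\,dv$, which is the formula for $\Delta$. By \eqref{M} and \eqref{W}, $\mathsf m_0\le C$ and $\mathsf m_0-|\mathsf m_1|\ge c$. Thus $|\beta(k)|\le1-c$. Finally, $L(k)-L(k')=(k^2-k'^2)(1-\beta(k)\beta(k'))$.
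\end{proof}

\begin{lemma}[Properties of $\gamma$]\label{rate}
For $0<k\le k_c$, the function $D(\cdot,k)$ has a unique root $\gamma\ge0$. In the notation of \S\ref{threshold},
\begin{equation}\label{mode}
\int\sigma\mu_e\theta(1-q)\,dv=k^2\beta_\gamma,\qquad\int\sigma\mu_e\hv_2\theta(1-q)\,dv=\gamma^2+k^2+\omega^2 .
\end{equation}
If $\delta=-L(k)$ is small, then $cz\le\delta\le Cz$, $\int e^{-\alpha}q\,dv\le Cz$, and
\begin{equation}\label{moments}
\int|\mu_e|\theta\theta_0q\,dv=\delta(1+O(z)),\qquad\int|\mu_e|\theta^2q^2dv=\tfrac12\delta(1+O(z)).
\end{equation}
\end{lemma}

\begin{proof}
The function $D(\cdot,k)$ increases continuously and strictly from $-\delta$ to $\infty$. The first identity in \eqref{mode} says that $\beta_\gamma$ is the maximizer. The second then says that $D(\gamma,k)=0$.

For $|\beta|\le1$, the image of the measure $|\mu_e|(\beta-\hv_2)^2dv$ under $v\mapsto\hv_1$ has density
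$$G_\beta(s)=\sum_\sigma\int|\mu_e|\,(\beta-p/e)^2\,e^3m^{-2}\,dp,\qquad e=m(1-s^2)^{-1/2}.$$
By \eqref{M} and \eqref{W}, $c\le G_\beta(0)\le C$ and $G_\beta(s)=G_\beta(0)+O(s^2)$ for $|s|\le\frac12$. Therefore, for $z\le1$,
$$\int|\mu_e|(\beta-\hv_2)^2q\,dv=\pi zG_\beta(0)+O(z^2),\qquad\int|\mu_e|(\beta-\hv_2)^2q^2dv=\tfrac\pi2zG_\beta(0)+O(z^2).$$
The same change of variables gives $\int e^{-\alpha}q\,dv\le Cz$.

Testing $D(\gamma,k)$ with $\beta(k)$, and $D(0,k)$ with $\beta_\gamma$, we find
$$\gamma^2+\int|\mu_e|\theta_0^2q\,dv\le\delta\le\gamma^2+\int|\mu_e|\theta^2q\,dv .$$
Since $q$ increases with $z$, the first inequality gives $z\le C\delta$ for small $\delta$. By \eqref{mode}, $|\beta_\gamma|\le1$ and $\beta_\gamma=\beta(k)+O(z)$. Hence $\delta=\pi zG_{\beta(k)}(0)+O(z^2)$, and \eqref{moments} follows.
\end{proof}

For $\gamma>0$, the identities \eqref{mode} say that $\psi=\ee^{\gamma t+ikx}$, $E_1=-ik\beta_\gamma\psi$ and $g-\mu=i\hv_1\mu_eT_+\psi$ solve the linearized system. Thus $\gamma$ is indeed the growth rate.

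\begin{lemma}[The mean mode]\label{hardy}
We have $\int|\mu_e|(\chi-\hv_2)^2dv\le\omega^2-\nu$ and $\nu\ge c$.
\end{lemma}

\begin{proof}
Let $e(s)=\sqrt{m^2+s^2}$. For $v_1>0$, the Cauchy-Schwarz inequality gives
$$(\chi-\hv_2)^2=\Big(\int_0^{v_1}\frac{ps\,ds}{e(s)^3}\Big)^2\le\int_0^{v_1}\frac{m^2ds}{e(s)^3}\int_0^{v_1}\frac{s^2ds}{e(s)^3}=\hv_1\int_0^{v_1}\frac{s^2ds}{e(s)^3}.$$
Multiply by $|\mu_e|$, use $|\mu_e|\hv_1=-\partial_{v_1}\mu$, and integrate by parts. By evenness in $v_1$, the integral in the statement is at most $\int\mu v_1^2e^{-3}dv=\omega^2-\nu$. By \eqref{W}, $\mu\ge c$ on a smaller disc around $(0,p_*)$, so $\nu\ge c$.
\end{proof}

Finally we compare \eqref{form} with the operator $\cL^0=\mathcal A_2^0+(\mathcal B^0)^*(\mathcal A_1^0)^{-1}\mathcal B^0$ of \cite{LS3,BA2}. Let $\mathcal P$ be the orthogonal projection onto the functions that are constant along the particle paths of the equilibrium. The three operators are
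\begin{gather*}
\mathcal A_1^0\phi=-\partial_x^2\phi-\int\mu_e(1-\mathcal P)\phi\,dv,\qquad\mathcal B^0a=\int\big(\mu_pa+\mu_e\mathcal P(\hv_2a)\big)dv,\\
\mathcal A_2^0a=-\partial_x^2a-\int\hv_2\big(\mu_pa+\mu_e\mathcal P(\hv_2a)\big)dv .
\end{gather*}

\begin{lemma}[Comparison with $\cL^0$]\label{compare}
In $1\frac12$ dimensions, under \eqref{M}, we have $\cL(a)\le\langle\cL^0a,a\rangle$. Equality holds if the set
$$\{x\in\R/P\mathbb Z:\ m(p-\sigma\psi^0(x))+\sigma\phi^0(x)<e\}$$
is connected for almost every $(\sigma,e,p)$ with $\mu_e<0$.
\end{lemma}

\begin{proof}
The integrations by parts in the proof of Lemma \ref{symbol} hold at each $x$. They show that the expression in braces in \eqref{form}, with $\mathcal P$ in place of $\Pi$, equals
$$\langle\mathcal A_2^0a,a\rangle+2\langle\mathcal B^0a,\phi\rangle-\langle\mathcal A_1^0\phi,\phi\rangle .$$
Its maximum over $\phi$ is $\langle\cL^0a,a\rangle$. The range of $\Pi$ lies in that of $\mathcal P$, which gives the inequality.

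Under the connectedness assumption, almost every nonempty level set of $(\sigma,e,p)$ with $\mu_e<0$ is either one path or two paths exchanged by $v_1\mapsto-v_1$. This reflection maps paths to paths, so it commutes with $\mathcal P$. Hence $\mathcal P=\Pi$ on functions that are even in $v_1$, and $\phi-\hv_2a$ is such a function.
\end{proof}

\end{document}
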